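\documentclass[a4paper,10pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\numberwithin{equation}{section}
\title[Strong asymptotic freeness with large coefficients]{The sharp coefficient dimension for the strong asymptotic freeness of Haar and deterministic matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Def}[Th]{Definition}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}

\renewcommand\leq\leqslant
\renewcommand\geq\geqslant
\def\eps{\varepsilon}
\def\Tr{\mathrm{Tr}}
\def\id{\mathrm{id}}
\def\fl{\mathrm{fl}}
\def\fr{\mathrm{f}}
\def\rd{\mathrm{r}}
\def\esp{\mathbb E}
\def\prob{\mathbb P}
\def\C{\mathbb C}
\def\etc{,\ldots ,}
\def\M{\mathrm{M}}
\def\limN{\underset{N \rightarrow \infty}\longrightarrow}

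\begin{document}

\begin{abstract}
We study polynomials of bounded degree in independent $N\times N$ Haar matrices (unitary, orthogonal or symplectic) and in arbitrary bounded deterministic matrices, whose coefficients are matrices of size $D_N$. We prove that their norm is asymptotically given by the reduced free product as soon as $\log D_N=o(N^2)$, and that this condition cannot be weakened. The same holds for the GUE, the GOE and the GSE. The case $D_N=1$ contains the theorem of Collins and Male. The largest range known so far, due to Chen, Garza-Vargas and van Handel, was $\log D_N=o(N)$. Our result settles a question of Pisier. We give applications to tensor models and to operator spaces.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

\noindent By a Haar matrix of size $N$ we mean a random matrix uniformly distributed on one of the three classical groups $\mathrm U(N)$, $\mathrm O(N)$ and $\mathrm{Sp}(N/2)$, all seen as subgroups of $\mathrm U(N)$. The Gaussian ensembles GUE, GOE and GSE are seen as $N\times N$ complex Hermitian matrices, normalized so that their limiting spectrum is $[-2,2]$. In the symplectic cases $N$ is even. We write $\tau_N$ for the normalized trace of $\M_N=\M_N(\C)$, $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the non-normalized Hilbert--Schmidt norm.

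We use the following vocabulary (see \cite{AGZ} for background on free probability).

\begin{Def}~
\begin{enumerate}
\item Tuples $\mathbf a_N$ in $\mathcal C^*$-algebras with faithful tracial states {\bf converge strongly} to a tuple $\mathbf a$ if the trace and the norm of every $*$-polynomial in $\mathbf a_N$ converge to those of the same polynomial in $\mathbf a$.
\item The symbols $\mathbf u=(u_1\etc u_p)$ and $\mathbf s=(s_1\etc s_p)$ denote free Haar unitaries and a free semicircular system. When they appear together with $N\times N$ matrices, they are {\bf free from} $(\M_N,\tau_N)$, and norms are taken in the reduced free product.
\item The integers $p$ and $q$ being fixed, $\mathcal P(d,D)$ is the set of {\bf polynomials with matrix coefficients}
$$P=\sum_w a_w\otimes w,\qquad a_w\in \M_D,\quad \|a_w\|\leq 1,$$
where $w$ runs over the $*$-monomials of degree at most $d$ in $p+q$ indeterminates. We abbreviate $P(\mathbf U,\mathbf U^*,\mathbf Y,\mathbf Y^*)$ to $P(\mathbf U,\mathbf Y)$.
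\end{enumerate}
\end{Def}

\noindent Haagerup and Thorbj\o rnsen \cite{HT} discovered that independent GUE matrices converge strongly. Schultz \cite{SCH} treated the GOE and the GSE, and Male \cite{MAL} added deterministic matrices to the GUE. Collins and Male then obtained the following.

\begin{Th}[\cite{CM} Haar and deterministic matrices]\label{thm:CM}~\\
Let $\mathbf U_N$ be a $p$-tuple of independent unitary Haar matrices and let $\mathbf Y_N$ be a $q$-tuple of $N\times N$ matrices, independent of $\mathbf U_N$, which almost surely converges strongly to $\mathbf y$. Then almost surely $(\mathbf U_N,\mathbf Y_N)$ converges strongly to $(\mathbf u,\mathbf y)$, with $\mathbf u$ free from $\mathbf y$.
\end{Th}

\noindent This statement extends automatically to polynomials with matrix coefficients of a fixed size $D$. Pisier \cite{PIS} asked how fast $D$ may grow with $N$, and much work has been devoted to this question. Sizes smaller than $N$ were reached in \cite{PIS,CGP,PAR1,BBvH,PAR2}, the last four papers allowing deterministic matrices. Without deterministic matrices, Bordenave and Collins \cite{BC} reached $\exp(N^\alpha)$ for a small $\alpha>0$, Magee and de la Salle \cite{MdlS} reached $\exp(N^{1/2-o(1)})$, and Parraud \cite{PAR3} reached $\exp(o(N^{2/3}))$. The largest range that we know of is the following.

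\begin{Th}[\cite{CGVvH} Coefficients of subexponential size]\label{thm:CGVvH}~\\
Let $\mathbf G_N$ be a $p$-tuple of independent GUE, GOE or GSE matrices, and let $P_N$ be polynomials of bounded degree with coefficients of size $D_N$. If $\log D_N=o(N)$, then almost surely $\|P_N(\mathbf G_N)\|=(1+o(1))\|P_N(\mathbf s)\|$. The same holds for Haar matrices, with $\mathbf u$ in place of $\mathbf s$.
\end{Th}

\noindent In the other direction, an argument of Pisier shows that the conclusion can fail when $\log D_N$ is of order $N^2$. What happens between $N$ and $N^2$ is left open in \cite[Section 1.3.1]{CGVvH}. Our main result covers this whole range. It also allows deterministic matrices, which are not required to converge in any sense.

\begin{Th}[The strong asymptotic freeness of $\mathbf U_N,\mathbf Y_N$ with large coefficients]\label{MainTh}~\\
For all $p,q,d$ and $\eps>0$ there exists $c>0$ with the following property. For $N\geq 1/c$, consider
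\begin{itemize}
\item a $p$-tuple $\mathbf U_N$ of independent Haar matrices of one of the three classical groups,
\item a $q$-tuple $\mathbf Y_N$ of deterministic $N\times N$ matrices of norm at most one,
\item a deterministic polynomial $P\in\mathcal P(d,D)$, where $D\leq \exp(cN^2)$.
\end{itemize}
Then
$$\prob\Big(\ \Big|\, \|P(\mathbf U_N,\mathbf Y_N)\|-\|P(\mathbf u,\mathbf Y_N)\|\,\Big|>\eps\Big)\leq e^{-cN}.$$
In particular, if $P_N\in\mathcal P(d,D_N)$ and $\log D_N=o(N^2)$, then almost surely
\begin{equation}\label{eq:main}
\|P_N(\mathbf U_N,\mathbf Y_N)\|-\|P_N(\mathbf u,\mathbf Y_N)\|\limN 0 .
\end{equation}
\end{Th}

\noindent By conditioning, $P$ and $\mathbf Y_N$ may be random, provided that they are independent of $\mathbf U_N$. When $q=0$, the coefficients of the reduced words are bounded by $\|P(\mathbf u)\|$, so that \eqref{eq:main} gives the multiplicative form used in Theorem \ref{thm:CGVvH}. Theorem \ref{thm:CM} is recovered in Corollary \ref{cor:tensor} below. We deduce Theorem \ref{MainTh} from its Gaussian counterpart.

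\begin{Th}[The strong asymptotic freeness of $\mathbf G_N,\mathbf Y_N$ with large coefficients]\label{thm:Gauss}~\\
Theorem \ref{MainTh} remains true if $\mathbf U_N$ is replaced by a $p$-tuple $\mathbf G_N$ of independent GUE, GOE or GSE matrices, and $\mathbf u$ by $\mathbf s$.
\end{Th}

\noindent The condition $\log D_N=o(N^2)$ is also necessary. A refinement of Pisier's example gives a failure at $\exp(\delta N^2)$ for arbitrarily small $\delta$.

\begin{Th}[The optimality of the range]\label{thm:sharp}~\\
Let $p=2$ and $q=0$. For all $\delta>0$ and $M\geq 1$ there exist $d$ and deterministic polynomials $P_N\in\mathcal P(d,D_N)$, with $D_N\leq\exp(\delta N^2)$ for $N$ large, such that almost surely
$$\liminf_{N\to\infty}\|P_N(\mathbf U_N)\|>M\limsup_{N\to\infty}\|P_N(\mathbf u)\|.$$
The same holds for $\mathbf G_N$ and $\mathbf s$.
\end{Th}

\noindent Since coefficients can be padded with zeros, \eqref{eq:main} holds for all choices of the data if and only if $\log D_N=o(N^2)$. The constant $c$ of Theorem \ref{MainTh} comes from a compactness argument and is not effective. In particular we do not recover the rates of convergence that \cite{CGVvH} provides for smaller coefficients.

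\medskip
As explained in \cite{CGVvH}, no bound on the expected number of outlying eigenvalues can go beyond $\log D_N=O(N)$. Indeed, outliers do occur with probability $e^{-CN}$, and they may have multiplicity $D_N$. Our proof does not count them. It rests on three facts.
\begin{enumerate}
\item The outlying eigenvectors in $\C^{D_N}\otimes\C^N$ are almost orthogonal to all tensors of rank $o(N)$, whatever $D_N$ is. We call this property flatness.
\item The compression of an independent Gaussian matrix to the outlying eigenvectors has a small norm. This is proved in the Wiener chaos of degree $o(N^2)$, by means of the representation theory of the unitary group and of flatness.
\item Differentiating the second fact along a rotation of the Gaussian matrices yields free creation operators on the space of outliers. This forces the space to be zero.
\end{enumerate}

Several tools are borrowed from earlier work. The splitting of a Gaussian matrix into creation and annihilation operators on a chaos of bounded degree is the basis of the matrix concentration inequalities of Bandeira, Kunisky, Nizi\'c-Nikolac, Pesenti and Wang \cite{BKNPW}. There the resulting ``crossing term'' is bounded uniformly over the chaos, which for our models requires $\log D_N=o(N)$. To go further, we use the averages over highest weight vectors known from quantum state estimation and de Finetti theorems \cite{KEY,CKMR}. Toeplitz--Pimsner algebras were used to compare free models in Shlyakhtenko's appendix to \cite{MAL}, and recently in \cite{GKE}. The passage from polynomials to smooth functions through Bernstein's inequality is in the spirit of \cite{CGVTvH,CGVvH}. The transfer to Haar matrices is the coupling of \cite{CM}.

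\medskip
Applications are given in Section \ref{sec:application}. Theorems \ref{thm:Gauss}, \ref{MainTh} and \ref{thm:sharp} are proved in Sections \ref{sec:Gauss}, \ref{sec:Haar} and \ref{sec:sharp}, and Corollary \ref{cor:tensor} in Section \ref{sec:cor}. The appendix contains the estimate from representation theory.

\section{Applications}\label{sec:application}

\subsection{The strong convergence of tensor models}

When the deterministic data converge, Theorem \ref{MainTh} takes the form of Theorem \ref{thm:CM}.

\begin{Cor}\label{cor:tensor}
Let $\mathbf U_N$ be as in Theorem \ref{MainTh}. Let $\mathbf A_N$ and $\mathbf Y_N$ be tuples of deterministic matrices of sizes $D_N$ and $N$. Assume that:
\begin{enumerate}
\item $\log D_N=o(N^2)$,
\item $(\mathbf A_N\otimes 1,1\otimes\mathbf Y_N)$ converges strongly to $(\mathbf a\otimes 1,1\otimes\mathbf y)$, in the minimal tensor product of two $\mathcal C^*$-algebras with faithful tracial states.
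\end{enumerate}
Then almost surely $(\mathbf A_N\otimes 1,1\otimes\mathbf U_N,1\otimes \mathbf Y_N)$ converges strongly to $(\mathbf a\otimes 1,1\otimes\mathbf u,1\otimes\mathbf y)$, with $\mathbf u$ free from $\mathbf y$.
\end{Cor}

\noindent The second assumption is clearly necessary. In the absence of $\mathbf Y_N$, it just says that $\mathbf A_N$ converges strongly. In the absence of $\mathbf A_N$, we obtain Theorem \ref{thm:CM} for each of the three groups.

\subsection{Questions from operator space theory}

\subsubsection{A uniform absorption principle}
If $V_1\etc V_p$ are unitaries, then $\sum_i(V_i\otimes u_i+V_i^*\otimes u_i^*)$ has norm $2\sqrt{2p-1}$, by Fell's absorption principle and Kesten's theorem \cite{KES}. We may apply Theorem \ref{MainTh} to a direct sum of such tuples. Hence, for each $\eps>0$ there is $c>0$ such that, for $N$ large and with probability at least $1-e^{-cN}$, the bound
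$$\Big\|\sum_{i=1}^p\big(V_i\otimes U_i^{(N)}+V_i^*\otimes U_i^{(N)*}\big)\Big\|\leq 2\sqrt{2p-1}+\eps$$
holds simultaneously over any prescribed family of $\exp(cN^2)$ tuples of unitary matrices of size at most $\exp(cN^2)$. For instance, it holds for \emph{all} tuples of permutation matrices of size $o(N^2/\log N)$.

\subsubsection{Coefficients in an operator space}
Let $E$ be a finite dimensional operator space. For a linear map $f$ on $E$, put $\|f\|_N=\|f\otimes\id_{\M_N}\|$. Following \cite{PIS}, let $K_E(N,C)$ be the least $K$ for which there is an isomorphism $f$ from $E$ onto a subspace of $\M_K$ with $\|f\|_N\|f^{-1}\|_N\leq C$. The next statement is proved in \cite{CGVvH} (for Gaussian matrices) when $\log K_E(N,C)=o(N)$, and the deduction is the same.

\begin{Cor}
If $\log K_E(N,C)=o(N^2)$, then for every $*$-polynomial $P$ with coefficients in $E$, almost surely $\limsup_N\|P(\mathbf U_N)\|\leq C\|P(\mathbf u)\|_{\min}$.
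\end{Cor}

\begin{proof}
Choose maps $f_N$ as above with $\|f_N\|_N\leq1$ and $\|f_N^{-1}\|_N\leq C$, and let $P_N$ be obtained by applying $f_N$ to the coefficients of $P$. By \eqref{eq:main},
$$\|P(\mathbf U_N)\|\leq C\|P_N(\mathbf U_N)\|\leq C\|P_N(\mathbf u)\|+o(1).$$
The algebra $\mathcal C^*(\mathbf u)$ is exact \cite{BO}. So for any $\eps>0$, the span of the monomials of $P(\mathbf u)$ is $(1+\eps)$-completely isomorphic to a subspace of some $\M_k$. For $N\geq k$ this gives $\|P_N(\mathbf u)\|\leq(1+\eps)\|P(\mathbf u)\|_{\min}$.
\end{proof}

\section{Proof of Theorem \ref{thm:Gauss}}\label{sec:Gauss}

\noindent We introduce two limiting seminorms, a random one and a free one, and we have to show that they are equal. Step 1 gives one inequality. Steps 2 and 3 prove the compression estimate. Step 4 deduces the other inequality under a flatness assumption, and Step 5 verifies this assumption.

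\subsection{Preliminaries}

\subsubsection{The Gaussian ensembles}
In view of Section \ref{sec:Haar}, we treat five ensembles. Let $H$ be a GUE matrix and let $J_0$ be either the identity or the standard symplectic matrix. We take
\begin{equation}\label{eq:five}
G=H\qquad\text{or}\qquad G=\big(H\pm J_0H^TJ_0^{-1}\big)/\sqrt2 .
\end{equation}
The sign $+$ gives the GOE and the GSE. With the sign $-$, the matrix $iG$ is an invariant Gaussian element of the Lie algebra of $\mathrm O(N)$ or $\mathrm{Sp}(N/2)$. In each case $G=\sum_{\alpha\in I}g_\alpha E_\alpha$, where the $g_\alpha$ are independent standard real Gaussian variables and the $E_\alpha$ are orthogonal Hermitian matrices. For $z\in\C^I$ and $B\in\M_N$ one has
\begin{equation}\label{eq:cov}
\Big\|\sum_\alpha z_\alpha E_\alpha\Big\|_2^2\leq\frac2N|z|^2,\qquad \Big\|\sum_\alpha E_\alpha BE_\alpha-\tau_N(B)1\Big\|\leq\frac{\|B\|}N .
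\end{equation}
The second bound follows from $\esp[HBH]=\tau_N(B)1$ and $\esp[HBH^T]=B^T/N$. As $\|G\|\leq\sqrt2\|H\|$, the moments of $\|G\|$ are bounded and $\prob(\|G\|>3)\leq Ce^{-cN}$.

Let $\mathcal O_N$ be the convex set of Gaussian coordinates on which all the matrices of $\mathbf G_N$ have norm at most $3$. On $\mathcal O_N$, a monomial in $(\mathbf G_N,\mathbf Y_N)$ is a $C/\sqrt N$-Lipschitz function with values in $(\M_N,\|\cdot\|_2)$. We extend Lipschitz functions from $\mathcal O_N$ by composing with the nearest point projection. Gaussian concentration then gives
\begin{equation}\label{eq:conc}
\prob\Big(\ \Big|\,\|P(\mathbf G_N,\mathbf Y_N)\|-\esp\|P(\mathbf G_N,\mathbf Y_N)\|\,\Big|>\eps\Big)\leq Ce^{-cN}
\end{equation}
for $P\in\mathcal P(d,D)$, with constants depending only on $p,q,d,\eps$. The same holds for normalized traces of monomials. It therefore suffices to prove that
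\begin{equation}\label{eq:goal}
\esp\|P_N(\mathbf G_N,\mathbf Y_N)\|-\|P_N(\mathbf s,\mathbf Y_N)\|\limN0\qquad\text{if } P_N\in\mathcal P(d,D_N),\ \log D_N=o(N^2),
\end{equation}
where $N$ runs over an arbitrary infinite set. Indeed, \eqref{eq:goal} implies by contradiction that for some $c>0$ this difference is at most $\eps/2$ in absolute value whenever $N\geq1/c$ and $\log D\leq cN^2$.

\subsubsection{Two seminorms}
Fix such sequences, and let $\mathbf A_N$ be the tuple of coefficients of $P_N$. Let $\mathbf G'_N$ be an independent copy of $\mathbf G_N$, and let $(\mathbf s,\mathbf s')$ be a semicircular system of $2p$ variables, free from $\M_N$. With self-adjoint indeterminates $x_i,x_i'$, consider the $*$-algebras
$$\mathcal Q'=\C\langle\mathbf a,\mathbf a^*\rangle\otimes\C\langle\mathbf y,\mathbf y^*,\mathbf x,\mathbf x'\rangle\ \supset\ \mathcal Q\ \supset\ \mathcal Q_0 ,$$
where the elements of $\mathcal Q$ do not involve $\mathbf x'$, and those of $\mathcal Q_0$ involve neither $\mathbf x$ nor $\mathbf x'$. From now on, the degree is the degree in $(\mathbf x,\mathbf x')$. For $P\in\mathcal Q'$, write $P^N$ for its value at $(\mathbf A_N,\mathbf Y_N,\mathbf G_N,\mathbf G_N')$, and $P^N_\fr$ for its value at $(\mathbf A_N,\mathbf Y_N,\mathbf s,\mathbf s')$. By diagonal extraction, we may assume that the limits
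$$\|P\|_\rd=\lim_N\esp\|P^N\|,\qquad\|P\|_\fr=\lim_N\|P^N_\fr\|$$
exist for all $P$, and that the trace of $w(\mathbf Y_N,\mathbf s)$ has a limit $\tau(w)$ for each monomial $w$ in $\mathbf y,\mathbf y^*,\mathbf x$. By \eqref{eq:conc}, $\|P^N\|\to\|P\|_\rd$ almost surely and in all $L^k$, $k<\infty$. So both limits are $\mathcal C^*$-seminorms. Our aim is to show that they agree on $\mathcal Q$.

The functional $\tau$ is tracial and satisfies the Schwinger--Dyson equation
\begin{equation}\label{eq:SD}
\tau(x_iw)=\sum_{w=w_1x_iw_2}\tau(w_1)\tau(w_2).
\end{equation}
Gaussian integration by parts, \eqref{eq:cov} and concentration show, by induction on the degree, that $\tau_N(w(\mathbf Y_N,\mathbf G_N))\to\tau(w)$ almost surely and in all $L^k$. We define linear maps on $\mathcal Q$ by
$$\eta(a\otimes w)=\tau(w)\,a\otimes1,\qquad\nabla_i(a\otimes w)=\sum_{w=w_1x_iw_2}\tau(w_1)\,a\otimes w_2,\qquad\Gamma_iP=x_iP-\nabla_iP .$$
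The slice maps are contractive, so $\|\eta(P)\|_\rd=\|\eta(P)\|_\fr\leq\|P\|_\fr$. We claim that
\begin{equation}\label{eq:alg}
\nabla_i(b\,\Gamma_jP)=\delta_{ij}\,\eta(b)P\qquad(b\in\mathcal Q_0,\ P\in\mathcal Q).
\end{equation}
It is enough to check this for monomials $b,P$ with scalar coefficients. Then
$$\nabla_i(bx_jP)=\delta_{ij}\tau(b)P+\sum_{P=w_1x_iw_2}\tau(bx_jw_1)w_2 .$$
By \eqref{eq:SD}, the last sum equals $\sum_{P=w_3x_jw_4x_iw_2}\tau(w_3)\tau(bw_4)w_2=\nabla_i(b\nabla_jP)$, as claimed.

\subsection{Step 1: the Fock module and the lower bound}

The two seminorms agree on $\mathcal Q_0$. Let $\mathcal B$ be the corresponding separated completion of $\mathcal Q_0$. The map $\eta$ extends to a unital completely positive map on $\mathcal B$. Let $\mathcal M$ be the full Fock module of the correspondence $(\mathcal B\otimes_\eta\mathcal B)^{\oplus p}$, see \cite{SHL} or \cite[Section 4.6]{BO}. It is a Hilbert $\mathcal B$-module with a left action of $\mathcal B$, a vacuum vector $\Omega$ and creation operators $\ell_1\etc\ell_p$, such that
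$$\ell_i^*b\ell_j=\delta_{ij}\eta(b),\qquad\ell_i^*b\Omega=0\qquad(b\in\mathcal B).$$
The vectors $b_0\ell_{i_1}b_1\cdots\ell_{i_k}b_k\Omega$ span a dense subspace. We need the following universal property.

\begin{Th}[\cite{PIM}, {\cite[Corollary 2.2]{FR}} The universality of the Toeplitz--Pimsner algebra]\label{thm:Pim}~\\
Let $\rho$ be a unital $*$-homomorphism from $\mathcal B$ to a $\mathcal C^*$-algebra containing elements $v_1\etc v_p$ such that $v_i^*\rho(b)v_j=\delta_{ij}\rho(\eta(b))$ for all $b\in\mathcal B$. Then $b\mapsto\rho(b)$, $\ell_i\mapsto v_i$ extends to a $*$-homomorphism on the $\mathcal C^*$-algebra of operators on $\mathcal M$ generated by $\mathcal B$ and the $\ell_i$.
\end{Th}

\noindent Let $\mathcal Q$ act on $\mathcal M$ through $x_i\mapsto\ell_i+\ell_i^*$, and denote by $\|\cdot\|_{\mathcal M}$ the resulting seminorm.

\begin{Lem}[The comparison with the Fock module]\label{lem:Fock}
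For $P\in\mathcal Q$ one has $\|P\|_\fr=\|P\|_{\mathcal M}\leq\|P\|_\rd$.
\end{Lem}

\begin{proof}
Write $s_i=l_i+l_i^*$, where the $l_i$ are the creation operators of a full Fock space, taken free from $\M_N$. Then $l_i^*Bl_j=\delta_{ij}\tau_N(B)$ for $B\in\M_N$. Theorem \ref{thm:Pim}, applied in the algebra of bounded sequences modulo null sequences, gives $\|P\|_\fr\leq\|P\|_{\mathcal M}$.

Next, $(\nabla_iP)\Omega=\ell_i^*P\Omega$ for all $i$ and $P\in\mathcal Q$. This is clear in degree $0$. If it holds up to degree $k$, then $(\Gamma_jP)\Omega=\ell_jP\Omega$ up to degree $k$. By \eqref{eq:alg} it then holds for the elements $b\Gamma_jP$, hence up to degree $k+1$. It follows that $\mathcal Q\Omega$ is dense in $\mathcal M$. It also follows that $\langle\Omega,P\Omega\rangle=\mathcal E(P)$, where $\mathcal E:\mathcal Q\to\mathcal Q_0$ is defined recursively by $\mathcal E(b)=b$ and $\mathcal E(bx_iP)=b\,\mathcal E(\nabla_iP)$ for $b\in\mathcal Q_0$.

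By integration by parts and \eqref{eq:cov}, the matrices $\esp[P^N]$ obey the same recursion up to errors that tend to zero in norm. Hence $\|\esp[P^N]-\mathcal E(P)^N\|\to0$. For $P,Q\in\mathcal Q$ we get
$$\|PQ\Omega\|^2=\lim_N\big\|\esp\big[(Q^*P^*PQ)^N\big]\big\|\leq\|P\|_\rd^2\lim_N\big\|\esp\big[(Q^*Q)^N\big]\big\|=\|P\|_\rd^2\,\|Q\Omega\|^2 .$$
Thus $\|P\|_{\mathcal M}\leq\|P\|_\rd$. The conditional expectation of $P^N_\fr$ onto $\M_{D_N}\otimes\M_N$ obeys the same approximate recursion, so the same argument gives $\|P\|_{\mathcal M}\leq\|P\|_\fr$.
\end{proof}

\subsection{Step 2: creation operators on flat vectors}

Let $\mathcal F$ be the $L^2$ space of the Gaussian vector $(g_\alpha)_{\alpha\in I}$, and $\mathcal F_{\leq\nu}$ the subspace of polynomials of degree at most $\nu$. The operators $c_\alpha=\partial_\alpha$ and $c_\alpha^*=g_\alpha-\partial_\alpha$ satisfy $c_\alpha c_\beta^*=\delta_{\alpha\beta}+c_\beta^*c_\alpha$. Operators are tacitly tensored with identities when needed.

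For an operator $R:\mathcal K'\to\mathcal K\otimes\C^{n_1}$ between finite dimensional Hilbert spaces and a real number $m\geq0$, we set
$$\fl_m(R)=\sup\big\{\|(1\otimes\Pi)R\|\ :\ \Pi\in\M_{n_1}\text{ an orthogonal projection of rank at most }m\big\}.$$

\begin{Lem}[The control of the crossing term]\label{lem:cross}
Let $(C_\alpha)_{\alpha\in I}$ be $n_2\times n_1$ matrices such that $\|\sum z_\alpha C_\alpha\|_2\leq v|z|$ for all $z\in\C^I$, where $v>0$. Let $\Lambda=\sum C_\alpha\otimes c_\alpha^*$. For all $\kappa>0$ and $\nu\geq1$, there is an orthogonal projection $F$ on $\C^{n_1}\otimes\mathcal F_{\leq\nu}$ such that:
\begin{enumerate}
\item $\|\Lambda\phi\|^2\leq\sum_\alpha\|C_\alpha\phi\|^2+2\kappa v^2\|\phi\|^2$ whenever $F\phi=\phi$,
\item for every $R:\mathcal K'\to\mathcal K\otimes\C^{n_1}$,
$$\big\|(1-F)(R\otimes1_{\mathcal F_{\leq\nu}})\big\|\leq\frac{\sqrt\nu}\kappa\|R\|+\Big(1+\frac{2n_1}\kappa\Big)^{1/2}\fl_{2\nu/\kappa}(R).$$
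\end{enumerate}
\end{Lem}

\begin{proof}
We have $\Lambda^*\Lambda=\sum_\alpha C_\alpha^*C_\alpha+\sum_{\alpha,\beta}C_\alpha^*C_\beta\otimes c_\beta^*c_\alpha$. This operator preserves each chaos, so we construct $F$ on the chaos of a given order $k\leq\nu$. That chaos is the symmetric part of $\mathcal H^{\otimes k}$, where $\mathcal H=\C^I$ has basis $(e_\alpha)$. On it, the second sum is the restriction of $v^2K$, where
$$K=\sum_{j=1}^kh_{0j},\qquad h=v^{-2}\sum_{\alpha,\beta}C_\alpha^*C_\beta\otimes e_\beta e_\alpha^* ,$$
and $h_{0j}$ is $h$ acting on $\C^{n_1}$ and on the $j$-th copy of $\mathcal H$. The operator $K$ is self-adjoint and commutes with the permutations of the copies. We let $F$ be its spectral projection for $(-\infty,2\kappa]$. Then (1) holds.

To prove (2) we dilate $K$. Let $(f_l)$ be an orthonormal basis of $\C^{n_2}$, and define
$$W_0:\mathcal H\to\C^{n_1}\otimes\C^{n_2},\qquad W_0e_\alpha=v^{-1}\sum_lC_\alpha^*f_l\otimes f_l .$$
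By assumption $W_0$ is a contraction. If $\Sigma$ is the flip of the two copies of $\C^{n_1}$, then for $\xi,\xi'\in\C^{n_1}$,
$$\big\langle\xi'\otimes W_0e_\beta,\ \Sigma(\xi\otimes W_0e_\alpha)\big\rangle=v^{-2}\sum_l\langle\xi',C_\alpha^*f_l\rangle\langle C_\beta^*f_l,\xi\rangle=v^{-2}\langle\xi',C_\alpha^*C_\beta\xi\rangle .$$
Thus $h=W_0^*\Sigma W_0$. Consider the isometry $W\xi=(W_0\xi,(1-W_0^*W_0)^{1/2}\xi)$ from $\mathcal H$ to $\tilde{\mathcal H}=(\C^{n_1}\otimes\C^{n_2})\oplus\mathcal H$. Put $\tilde h=\Sigma\oplus0$, $\mathbf W=1\otimes W^{\otimes k}$ and $J=\sum_j\tilde h_{0j}$. Then
$$J\mathbf W-\mathbf WK=\sum_{j=1}^k(1-WW^*)_j\,\tilde h_{0j}\mathbf W .$$
The terms on the right are contractions with orthogonal ranges. Hence $\|J\mathbf W-\mathbf WK\|\leq\sqrt\nu$.

Let $E$ be the spectral projection of $J$ for $[\kappa,\infty)$, and let $Z=(1-E)\mathbf W(1-F)$. Then $\|JZ-ZK\|\leq\sqrt\nu$. Since $J\leq\kappa$ on the range of $1-E$ and $K\geq2\kappa$ on the range of $1-F$, the formula $Z=-\int_0^\infty e^{tJ}(JZ-ZK)e^{-tK}dt$ gives $\|Z\|\leq\sqrt\nu/\kappa$. As $1-F=(1-F)\mathbf W^*\mathbf W$, we obtain
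$$\|(1-F)(R\otimes1)\|\leq\frac{\sqrt\nu}\kappa\|R\|+\big\|E(R\otimes1_{\tilde{\mathcal H}^{\otimes k}})\big\|.$$
Finally, let $\mathrm U(n_1)$ act on $\tilde{\mathcal H}$ by the defining representation on the factor $\C^{n_1}$, and trivially elsewhere. The resulting representation $\rho$ on $\tilde{\mathcal H}^{\otimes k}$ is polynomial of degree at most $\nu$, and $J=\sum_{i,j}e_{ij}\otimes d\rho(e_{ji})$. Proposition \ref{prop:rep} of the appendix bounds the last term as required.
\end{proof}

\noindent We now fix integers $\nu_N$ such that
\begin{equation}\label{eq:nu}
\log(ND_N)=o(\nu_N),\qquad\nu_N=o(N^2).
\end{equation}
A bounded sequence of operators $R_N$ is called {\bf flat} if $\fl_{t\nu_N/N}(R_N)\to0$ for every $t>0$. In the next two statements, all objects depend on $N$, and we omit this index.

\begin{Lem}[The regularization of flat vectors]\label{lem:reg}
In Lemma \ref{lem:cross}, assume that $n_1,n_2=O(N)$ and $v^2=O(1/N)$. Let $\phi=R\Psi$, where $R$ is flat and $\Psi$ is a vector valued polynomial of degree at most $\nu_N$ with $\|\Psi\|\leq1$. Then there are vector valued polynomials $\phi'$ such that
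$$\|\phi'-\phi\|\to0,\qquad\|\Lambda\phi'\|^2\leq\sum_\alpha\|C_\alpha\phi\|^2+o(1)=O(1).$$
\end{Lem}

\begin{proof}
For a unit vector $\xi$, the assumption on the $C_\alpha$ gives $\sum_\alpha|\langle f_l,C_\alpha\xi\rangle|^2\leq v^2$ for each $l$. So $\|\sum C_\alpha^*C_\alpha\|\leq n_2v^2=O(1)$. Take $\phi'=F\phi$ with $\kappa=\eps N$. For fixed $\eps$, part (2) of Lemma \ref{lem:cross} gives $\|\phi'-\phi\|\to0$, and the error in part (1) is $O(\eps)$. It remains to let $\eps$ tend to zero slowly enough.
\end{proof}

\subsection{Step 3: the compression of a Gaussian matrix}

\begin{Prop}[The compression estimate]\label{prop:comp}
Let $G$ be one of the matrices \eqref{eq:five}. Let $T$ and $S$ be deterministic elements of $\M_{D_N}\otimes\M_N$ such that:
\begin{itemize}
\item $T$ is flat and $\|T\|\leq1$,
\item $S=\sum_{j=1}^nt_j\otimes B_j$, with $n$ fixed and $\|t_j\|,\|B_j\|=O(1)$.
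\end{itemize}
Then
$$\esp\big\|T^*S^*(1\otimes G)ST\big\|\leq2\|S\|\,\big\|(\id\otimes\tau_N)(SS^*)\big\|^{1/2}+o(1).$$
\end{Prop}

\begin{proof}
Write $X=T^*S^*GST=\sum g_\alpha X_\alpha$. The law of $X$ is symmetric and its extreme eigenvalues concentrate, so $\esp\|X\|=\esp\lambda_{\max}(X)+o(1)$.

\smallskip\noindent\emph{A test vector of low degree.}
Choose $\beta$ with $\log(ND_N)=o(\beta)$ and $\beta=o(\nu_N)$. Let $\sigma=e^{\beta X}/\Tr\,e^{\beta X}$ and $\Psi=\sigma^{1/2}$. We see $\Psi(g)$ as a unit vector of the space of Hilbert--Schmidt matrices, on which $\M_{D_N}\otimes\M_N$ acts by left multiplication. The entropy of $\sigma$ is at most $\log(ND_N)$, so
\begin{equation}\label{eq:Gibbs}
\langle\Psi,X\Psi\rangle=\esp\,\Tr(\sigma X)\geq\esp\lambda_{\max}(X)-\frac{\log(ND_N)}\beta=\esp\|X\|-o(1).
\end{equation}
The Cauchy--Schwarz inequality gives $\big(\frac{e^{a/2}-e^{b/2}}{a-b}\big)^2\leq\frac14\frac{e^a-e^b}{a-b}$ for real $a,b$. Differentiating the exponential in an eigenbasis of $\sigma$, we deduce that
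$$\|\partial_\alpha\Psi(g)\|_2^2\leq\frac14\Tr\big(\partial_\alpha\log\sigma\cdot\partial_\alpha\sigma\big)=\frac\beta4\Tr(X_\alpha\partial_\alpha\sigma).$$
Integrating by parts, we get $\sum_\alpha\|c_\alpha\Psi\|^2\leq\frac\beta4\esp\,\Tr(X\sigma)=O(\beta)$. Hence the projection $\Psi_0$ of $\Psi$ onto the polynomials of degree at most $\nu_N$ satisfies $\|\Psi-\Psi_0\|^2=O(\beta/\nu_N)\to0$. We put $\xi=T\Psi_0$.

\smallskip\noindent\emph{A cutoff.}
Write $G=L+L^*$ with $L=\sum E_\alpha\otimes c_\alpha^*$. Apply Lemma \ref{lem:reg} with $R=T$, taking for $C_\alpha$ the column with entries $E_\alpha B_1\etc E_\alpha B_n$. We obtain a polynomial $\xi'$ with $\|\xi'-\xi\|\to0$ and $\|LB_j\xi'\|=O(1)$ for all $j$. Let $\chi=\min(1,\max(0,4-\|G\|))$ and $\zeta=\chi\xi'$. By \eqref{eq:cov}, $\chi$ is a $\sqrt{2/N}$-Lipschitz function of $g$, and the commutator $L\chi-\chi L=-\sum(\partial_\alpha\chi)E_\alpha$ has norm at most $2/N$. Thus $\|LB_j\zeta\|=O(1)$. Since $\|G\|\leq4$ on the support of $\zeta$, we also get
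\begin{equation}\label{eq:adj}
\|L^*B_j\zeta\|\leq\|GB_j\zeta\|+\|LB_j\zeta\|=O(1).
\end{equation}
Recall that $\Psi(g)$ is a unit vector for every $g$ and that $\chi=1$ with probability tending to one. Therefore $\|\zeta-\chi T\Psi\|\to0$, $\|\zeta-\xi\|\to0$, and
\begin{equation}\label{eq:form}
\langle\Psi,X\Psi\rangle=\langle S\zeta,GS\zeta\rangle+o(1)=2\,\mathrm{Re}\sum_{j=1}^n\big\langle L^*B_j\zeta,\ t_j^*S\zeta\big\rangle+o(1).
\end{equation}

\smallskip\noindent\emph{Conclusion.}
Let $R$ be the column with entries $t_1^*ST\etc t_n^*ST$. It takes its values in $\C^{D_N}\otimes\C^{nN}$, and it is a sum of $n^2$ terms $(t\otimes B)T$, with $t$ and $B:\C^N\to\C^{nN}$ bounded. If $\Pi$ is a projection of rank at most $m$, then $\Pi B=\Pi B\Pi'$ for a projection $\Pi'$ of rank at most $m$. Hence $R$ is flat.

Apply Lemma \ref{lem:reg} to $\phi=R\Psi_0=(t_j^*S\xi)_j$, taking for $C_\alpha$ the row with entries $B_1^*E_\alpha\etc B_n^*E_\alpha$. Then $C_\alpha\phi=S^*E_\alpha S\xi$. We obtain $\phi'=(\phi'_j)$ such that $\|\phi_j'-t_j^*S\zeta\|\to0$ and, by \eqref{eq:cov},
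$$\|\Lambda\phi'\|^2\leq\Big\langle S\xi,\sum_\alpha E_\alpha SS^*E_\alpha\,S\xi\Big\rangle+o(1)\leq\|S\|^2\big\|(\id\otimes\tau_N)(SS^*)\big\|+o(1).$$
By \eqref{eq:adj} we may replace $t_j^*S\zeta$ by $\phi_j'$ in \eqref{eq:form}. Since $\sum_jB_j^*L\phi'_j=\Lambda\phi'$, this gives $\langle\Psi,X\Psi\rangle=2\,\mathrm{Re}\langle\zeta,\Lambda\phi'\rangle+o(1)$. We conclude with \eqref{eq:Gibbs} and $\|\zeta\|\leq1+o(1)$.
\end{proof}

\subsection{Step 4: from flatness to the absence of outliers}

\begin{Prop}[The equality of the seminorms]\label{prop:ideal}
Assume that for all $P\in\mathcal Q$ and $t>0$, almost surely
\begin{equation}\label{eq:F}
\limsup_{N\to\infty}\fl_{t\nu_N/N}(P^N)\leq2\|P\|_\fr .
\end{equation}
Then $\|P\|_\rd=\|P\|_\fr$ for all $P\in\mathcal Q$.
\end{Prop}

\begin{proof}
Let $\mathcal B\subset\mathcal C\subset\mathcal C'$ be the separated completions of $\mathcal Q_0\subset\mathcal Q\subset\mathcal Q'$ for $\|\cdot\|_\rd$. By Lemma \ref{lem:Fock}, $\|\cdot\|_\fr$ extends to a $\mathcal C^*$-seminorm on $\mathcal C$. Its kernel $\mathcal I$ is a closed two-sided ideal, the ideal of outliers.

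\smallskip\noindent\emph{(a) For $T,T'\in\mathcal I$, one has $T'^*x_i'T=0$ in $\mathcal C'$.}
By polarization we may assume that $T=T'$ and $\|T\|_\rd\leq1$. Let $\eps>0$. Take $e\in\mathcal I$ with $0\leq e\leq1$ and $\|eT-T\|_\rd\leq\eps$, and then $S\in\mathcal Q$ with $\|S-e\|_\rd\leq\eps$. Thus $\|S\|_\fr\leq\eps$.

By separability and Fubini's theorem, we can fix a realization of $(\mathbf G_N)$ for which \eqref{eq:F} holds for all $P$ and $t$, the traces of monomials converge to $\tau$, and for almost every realization of $(\mathbf G'_N)$ one has $\|Q^N\|\to\|Q\|_\rd$ for all $Q\in\mathcal Q'$. The map $P\mapsto(P^N)$ then embeds $\mathcal C$ in the algebra of bounded sequences modulo null sequences. Let $(T_N)$ be a sequence of contractions representing $T$. It is flat, by \eqref{eq:F} applied to polynomials close to $T$. The matrix $S^N$ has the form required in Proposition \ref{prop:comp}, and
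$$\big\|(\id\otimes\tau_N)(S^NS^{N*})\big\|\limN\|\eta(SS^*)\|_\rd\leq\eps^2 .$$
Apply that proposition to the $i$-th matrix of $\mathbf G_N'$. Fatou's lemma gives $\|T^*S^*x_i'ST\|_\rd\leq2(1+\eps)\eps$. Since $\|ST-T\|_\rd\leq2\eps$, the claim follows.

\smallskip\noindent\emph{(b) Two inequalities for polynomials.}
The rotations $x_i\mapsto\cos t\,x_i+\sin t\,x_i'$, $x_i'\mapsto-\sin t\,x_i+\cos t\,x_i'$ are automorphisms of $\mathcal Q'$ that preserve both seminorms. Let $\dot Q$ be the derivative at $t=0$ of the orbit of $Q$. If $Q$ has degree at most $k$, its orbit is a trigonometric polynomial of degree at most $k$. Bernstein's inequality gives $\|\dot Q\|\leq k\|Q\|$ for both seminorms.

On the span of the monomials that contain zero or two letters of $\mathbf x'$, define a $\mathcal Q$-bimodule map $\mathcal E'$ with values in $\mathcal Q$ by
$$\mathcal E'(Q)=Q,\qquad\mathcal E'(x_i'Qx_j')=\delta_{ij}\eta(Q)\qquad(Q\in\mathcal Q).$$
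Up to errors that vanish in the limit, $\mathcal E'$ is the conditional expectation given $\mathbf G_N$ in the random model, by \eqref{eq:cov}. In the free model it is likewise the conditional expectation onto the algebra generated by $\M_{D_N}\otimes\M_N$ and $\mathbf s$. So $\mathcal E'$ is contractive for both seminorms.

Let $P,P'\in\mathcal Q$ have degree at most $k$, and put $Q=P'^*x_i'P$. The definitions give
$$\mathcal E'(x_i'\dot P)=\nabla_iP,\qquad\mathcal E'(\dot Q)=(\nabla_iP')^*P-P'^*x_iP+P'^*\nabla_iP=P'^*\nabla_iP-(\Gamma_iP')^*P .$$
Therefore, for both seminorms,
\begin{align}
\|\nabla_iP\|&\leq3k\|P\|,\label{eq:B1}\\
\|P'^*\nabla_iP-(\Gamma_iP')^*P\|&\leq(2k+1)\|P'^*x_i'P\|.\label{eq:B2}
\end{align}

\smallskip\noindent\emph{(c) Smooth elements.}
Call $T\in\mathcal C$ smooth if there are $P_k\in\mathcal Q$ of degree at most $k$ such that $\|T-P_k\|_\rd=O(k^{-m})$ for every $m$. By \eqref{eq:B1} applied to $P_{k+1}-P_k$, the sequence $\nabla_iP_k$ then converges, again faster than any power of $k$. By \eqref{eq:B1} once more, the limit $\nabla_iT$ does not depend on the choice of $(P_k)$. Thus the smooth elements form a space that is stable under $\nabla_i$, $\Gamma_i$ and left multiplication by $\mathcal Q$, and on which \eqref{eq:alg} holds.

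Let $\mathcal I_0$ be the space of smooth elements of $\mathcal I$. If $T\in\mathcal I_0$, then $\|P_k\|_\fr=O(k^{-m})$ for every $m$, so $\|\nabla_iT\|_\fr=0$ by \eqref{eq:B1}. Hence $\mathcal I_0$ has the same stability properties. If $T,T'\in\mathcal I_0$ have approximations $P_k,P'_k$, then $\|P_k'^*x_i'P_k\|_\rd=O(k^{-m})$ by (a). So \eqref{eq:B2} gives the first of the identities
\begin{equation}\label{eq:IBP}
(\Gamma_iT')^*T=T'^*\nabla_iT,\qquad(\Gamma_iT')^*\,b\,\Gamma_jT=\delta_{ij}\,T'^*\eta(b)T\qquad(b\in\mathcal Q_0).
\end{equation}
The second follows from the first, applied to $b\Gamma_jT$ in place of $T$, and from \eqref{eq:alg}.

\smallskip\noindent\emph{(d) Creation operators on the outliers.}
Represent $\mathcal C$ faithfully on a Hilbert space $\mathcal K$. The closed span $\mathcal K_0$ of $\mathcal I_0\mathcal K$ is invariant under $\mathcal C$. By the second identity of \eqref{eq:IBP} with $b=1$, the formula
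$$v_i(T\xi)=(\Gamma_iT)\xi\qquad(T\in\mathcal I_0,\ \xi\in\mathcal K)$$
defines an isometry $v_i$ of $\mathcal K_0$. The same identity shows that $v_i^*bv_j=\delta_{ij}\eta(b)$ for $b\in\mathcal B$. The first identity shows that $v_i^*(T\xi)=(\nabla_iT)\xi$, so $x_i$ acts on $\mathcal K_0$ as $v_i+v_i^*$. By Theorem \ref{thm:Pim} and Lemma \ref{lem:Fock}, every $P\in\mathcal Q$ acts on $\mathcal K_0$ with norm at most $\|P\|_\fr$. Hence $\mathcal I$ acts by zero on $\mathcal K_0$. In particular $T^*T=0$ for $T\in\mathcal I_0$, that is, $\mathcal I_0=\{0\}$.

Suppose now that $\|P\|_\rd>\|P\|_\fr$ for some $P\in\mathcal Q$. Let $f$ be a $C^\infty$ function that vanishes on $[0,\|P\|_\fr^2]$ and equals $1$ at $\|P\|_\rd^2$. Then $f(P^*P)$ is a nonzero element of $\mathcal I$. It is smooth, because polynomials of degree $k$ approximate $f$ on a compact interval faster than any power of $k$. This is a contradiction.
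\end{proof}

\subsection{Step 5: the proof of flatness}

If $D_N\leq N$, we may take $\nu_N=\lceil\sqrt N\rceil$ in \eqref{eq:nu}. The left hand side of \eqref{eq:F} is then zero, since a projection of rank less than one vanishes. So \emph{\eqref{eq:goal} is proved when $D_N\leq N$}. We use this case to obtain a bound that is uniform over small coefficients.

\begin{Lem}[A uniform bound for coefficients of size $o(N)$]\label{lem:unif}
Let $w_1\etc w_n$ be monomials and let $m_N=o(N)$. For a tuple $b=(b_1\etc b_n)$ of $k\times k$ contractions, put
$$X_b=\sum_jb_j\otimes w_j(\mathbf G_N,\mathbf Y_N),\qquad X_b^\fr=\sum_jb_j\otimes w_j(\mathbf s,\mathbf Y_N).$$
For every $\eps>0$, almost surely for $N$ large, $\|X_b\|\leq3\|X_b^\fr\|+\eps$ for all $k\leq m_N$ and all $b$.
\end{Lem}

\begin{proof}
We see $\psi\in\C^k\otimes\C^N$ as a $k\times N$ matrix, with Schatten norms $\|\psi\|_1,\|\psi\|_2,\|\psi\|_\infty$. For $B\in\M_N$ we have $\langle\psi',(b_j\otimes B)\psi\rangle=\Tr(\psi'^*b_j\psi B^T)$. Hence
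\begin{equation}\label{eq:Holder}
|\langle\psi',(b_j\otimes B)\psi\rangle|\leq\|\psi\|_\infty\min\big(\|\psi'\|_2\|B\|_2,\ \|\psi'\|_1\|B\|\big),
\end{equation}
and the same holds with $\psi$ and $\psi'$ exchanged. Below, $C$ depends only on the monomials. Fix $r>1$ and $\eps'>0$, and let
$$\Phi_{k,b}=\sup\Big\{|\langle\psi',X_b\psi\rangle|\ :\ \|\psi\|_2=\|\psi'\|_2=1,\ \min(\|\psi\|_\infty,\|\psi'\|_\infty)\leq r/\sqrt k\Big\}.$$
By \eqref{eq:Holder}, $\Phi_{k,b}$ is a $Cr/\sqrt{kN}$-Lipschitz function on $\mathcal O_N$. By the case $D_N\leq N$ of \eqref{eq:goal}, for $N$ large the mean of its Lipschitz extension is at most
$$\esp\|X_b\|+C\,\prob(\mathcal O_N^c)\leq\|X_b^\fr\|+\eps',$$
uniformly in $k\leq N$ and $b$. So the probability that $\mathcal O_N$ occurs and $\Phi_{k,b}>\|X_b^\fr\|+2\eps'$ is at most $e^{-c_1kN}$, with $c_1>0$ independent of $k,b,N$. On $\mathcal O_N$, both $\Phi_{k,b}$ and $\|X_b^\fr\|$ are $C$-Lipschitz in $b$ for the operator norm. The set of tuples $b$ has an $\eps'/(2C)$-net with at most $e^{C_1k^2}$ elements, where $C_1$ is independent of $k$. Since $m_N=o(N)$, the sum $\sum_{k\leq m_N}e^{C_1k^2-c_1kN}$ is exponentially small in $N$. Thus almost surely, for $N$ large, $\mathcal O_N$ occurs and
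\begin{equation}\label{eq:Phi}
\Phi_{k,b}\leq\|X_b^\fr\|+3\eps'\qquad\text{for all }k\leq m_N\text{ and all }b.
\end{equation}

Now let $k\leq m_N$ and let $\psi,\psi'\in\C^k\otimes\C^N$ be arbitrary unit vectors. Write $\psi=\sum_{l\geq0}\psi_l$, where $\psi_l$ gathers the terms of the singular value decomposition with singular values in $(r^{-l-1},r^{-l}]$. Do the same for $\psi'$. We have $\|\psi'_{l'}\|_1\leq r^{l'+1}\|\psi'_{l'}\|_2^2$ and $\|\sum_{l\geq l'+2}\psi_l\|_\infty\leq r^{-l'-2}$. By \eqref{eq:Holder} and by symmetry, the pairs with $|l-l'|\geq2$ contribute at most $C/r$ in total to $|\langle\psi',X_b\psi\rangle|$.

Consider a pair with $|l-l'|\leq1$ and $\psi_l,\psi'_{l'}\neq0$. Let $k'$ be the larger of their two ranks. Choose isometries $V,V':\C^{k'}\to\C^k$ whose ranges contain the ranges of $\psi_l$ and $\psi'_{l'}$, and put $b'_j=V'^*b_jV$. Then $\|X_{b'}^\fr\|\leq\|X_b^\fr\|$. One of the two vectors has exactly $k'$ nonzero singular values, all within a factor $r$ of each other. After normalization its norm $\|\cdot\|_\infty$ is therefore at most $r/\sqrt{k'}$. So \eqref{eq:Phi} for $(k',b')$ gives
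$$|\langle\psi'_{l'},X_b\psi_l\rangle|\leq\big(\|X_b^\fr\|+3\eps'\big)\|\psi'_{l'}\|_2\|\psi_l\|_2 .$$
Summing with the Cauchy--Schwarz inequality, we get $\|X_b\|\leq3\|X_b^\fr\|+9\eps'+C/r$. It remains to take $r$ large and $\eps'$ small.
\end{proof}

\noindent We return to a general sequence with $\log D_N=o(N^2)$, and we check \eqref{eq:F}. Put $m_N=t\nu_N/N=o(N)$. If $\Pi$ has rank at most $m_N$, a unit vector $\psi$ in the range of $1\otimes\Pi$ belongs to $V\C^k\otimes\C^N$ for some $k\leq m_N$ and some isometry $V:\C^k\to\C^{D_N}$. Apply Lemma \ref{lem:unif}, after rescaling, to the monomials of $PP^*$ and to the compressions of its coefficients by $V$. Compression does not increase the free norm. Hence almost surely, uniformly in $\Pi$ and $\psi$,
$$\langle\psi,(PP^*)^N\psi\rangle\leq3\|(PP^*)^N_\fr\|+o(1)=3\|P\|_\fr^2+o(1).$$
This implies \eqref{eq:F}. Proposition \ref{prop:ideal} now gives \eqref{eq:goal}, and Theorem \ref{thm:Gauss} is proved for the five ensembles \eqref{eq:five}. \qed

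\section{Proof of Theorem \ref{MainTh}}\label{sec:Haar}

\noindent We first consider a Haar matrix $U$ on one of the connected groups $\mathrm U(N)$, $\mathrm{SO}(N)$, $\mathrm{Sp}(N/2)$. Let $G$ be the matrix \eqref{eq:five} for which $iG$ is Gaussian in the corresponding Lie algebra. Let $\mathbb K$ be $\mathrm U(N)$, $\mathrm O(N)$ or $\mathrm{Sp}(N/2)$ respectively. The laws of $U$ and $G$ are invariant under conjugation by $\mathbb K$.

In a fixed, suitably ordered orthonormal basis that diagonalizes the standard maximal torus, $G$ and $U$ are $\mathbb K$-conjugate to
$$\Delta_G=\mathrm{diag}(\lambda_1\etc\lambda_N),\qquad\Delta_U=\mathrm{diag}(e^{i\theta_1}\etc e^{i\theta_N}),$$
with $\lambda_1\leq\dots\leq\lambda_N$ and $-\pi\leq\theta_1\leq\dots\leq\theta_N\leq\pi$. In the orthogonal and symplectic cases both sequences are symmetric about $0$, and we use that $\mathbb K$ realizes all the permutations and sign changes of the coordinates of the torus. As in \cite{CM}, we couple the two matrices by setting $G=V\Delta_GV^*$ and $U=V\Delta_UV^*$, where $V$ is an independent Haar matrix on $\mathbb K$.

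Let $F_s$ be the distribution function of the semicircle law, and put $\varphi=\pi(2F_s-1)$ and $f=e^{i\varphi}$. The empirical measures of $(\varphi(\lambda_j))$ and of $(\theta_j)$ converge in probability to the uniform law on $[-\pi,\pi]$ (see \cite{MEC} for the latter). Both sequences are nondecreasing and take their values in this interval. Hence both are uniformly close to $\pi(2j/N-1)$, and
$$\|U-f(G)\|\limN0\quad\text{in probability.}$$
We couple the $p$ matrices independently. The variables $f(s_1)\etc f(s_p)$ are free Haar unitaries, free from $\M_N$. Approximate $f$ by polynomials, uniformly on $[-3,3]$. The result of Section \ref{sec:Gauss} then shows that \eqref{eq:main} holds in probability, hence also in $L^1$, since the variables are bounded.

The function $\mathbf U\mapsto\|P(\mathbf U,\mathbf Y_N)\|$ is Lipschitz for the Hilbert--Schmidt distance, with a constant depending only on $p,q,d$. Concentration of measure on products of the connected classical groups \cite[Theorem 5.17]{MEC} gives the analogue of \eqref{eq:conc}. The theorem follows, as Theorem \ref{thm:Gauss} followed from \eqref{eq:goal}.

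Finally, a Haar matrix on $\mathrm O(N)$ can be written $U_iR_i$, where $U_i$ is Haar on $\mathrm{SO}(N)$ and $R_i=\mathrm{diag}(\pm1,1\etc1)$ has an independent uniform sign. We condition on the $R_i$ and add them to the deterministic matrices. Since $u_1R_1\etc u_pR_p$ are again free Haar unitaries, free from $\M_N$, the orthogonal case follows. \qed

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

\noindent Pisier's example takes as coefficients the direct sum of a net of all possible values of the random matrices. We apply this idea in a corner of small trace.

Fix $n>(16M)^2$ and a small $\theta>0$. The elements $v_j=u_2^ju_1u_2^{-j}$, $0\leq j\leq n$, are free Haar unitaries. Let $\varphi$ be a continuous function from the unit circle to $[0,1]$, with $\int\varphi^2=\theta$, supported in an arc of normalized length at most $3\theta/2$. Put
$$b_j=\varphi(v_0)\,v_j\,\varphi(v_0),\qquad1\leq j\leq n,$$
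and let $V_j,B_j$ be the same functions of $\mathbf U_N$.

Realize $v_0\etc v_n$ as the generators of a free group in its regular representation. Let $e_j^\pm$ be the projection onto the reduced words that begin with $v_j^{\pm1}$. Then $v_j=e_j^+v_j+v_je_j^-$, and $e_i^\pm\varphi(v_0)^2e_j^\pm=\delta_{ij}\theta e_j^\pm$ for $i,j\geq1$. For contractions $a_j$, it follows that $\sum a_j\otimes\varphi(v_0)e_j^+v_j$ and $\sum a_j\otimes v_je_j^-\varphi(v_0)$ have norm at most $\sqrt{n\theta}$. Hence
\begin{equation}\label{eq:freeb}
\Big\|\sum_{j=1}^na_j\otimes b_j\Big\|\leq2\sqrt{n\theta}.
\end{equation}
In the same way $\|b_j\|\leq2\sqrt\theta$. By freeness, the trace of $b_j^*b_j$ is $\theta^2$.

Almost surely $\mathbf U_N$ converges strongly to $\mathbf u$. Since $\tau_N(|B_j|)\geq\tau_N(B_j^*B_j)/\|B_j\|$, we get $\liminf\tau_N(|B_j|)\geq\theta^{3/2}/2$. Moreover, for $N$ large, the range of $\varphi(V_0)$ is contained in the range of an isometry $W:\C^k\to\C^N$, where $k=\lceil2\theta N\rceil$.

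Let $\mathcal N$ be a $\frac12$-net of the unit ball of $\M_k$ for the operator norm, with at most $5^{2k^2}$ elements. Define the deterministic contractions
$$a_j=\bigoplus_{(\beta_1\etc\beta_n)\in\mathcal N^n}\beta_j .$$
Their size is at most $k\,5^{2nk^2}$, which is at most $\exp(\delta N^2)$ for $N$ large if $\theta$ is small enough. For each $j$ there is $\beta_j\in\mathcal N$ with $\mathrm{Re}\,\Tr(\beta_j^TW^*B_jW)\geq\frac12\Tr|B_j|$. We test the corresponding block of $\sum a_j\otimes B_j$ on the unit vector $k^{-1/2}\sum_le_l\otimes We_l$, and we obtain
$$\liminf_N\Big\|\sum_{j=1}^na_j\otimes B_j\Big\|\geq\liminf_N\frac1{2k}\sum_{j=1}^n\Tr|B_j|\geq\frac{n\sqrt\theta}8>M\cdot2\sqrt{n\theta}.$$
We compare this with \eqref{eq:freeb}. It remains to replace $\varphi$ by a close enough trigonometric polynomial, and to rescale the coefficients.

We have only used that the matrices $\mathbf U_N$ are unitary and converge strongly to $\mathbf u$. This also holds for the matrices $f(G_i)$, with $f$ as in Section \ref{sec:Haar}. Approximating $f$ by a polynomial gives the Gaussian statement. \qed

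\section{Proof of Corollary \ref{cor:tensor}}\label{sec:cor}

\noindent After rescaling, we may assume that all the deterministic matrices are contractions. The trace of a simple tensor is the product of the traces. So the convergence of traces follows from that of $\mathbf A_N$ and from the asymptotic freeness of $\mathbf U_N$ and $\mathbf Y_N$, which is classical and also follows from Sections \ref{sec:Gauss} and \ref{sec:Haar}.

For the norms, by \eqref{eq:main} it is enough to show that $\|P(\mathbf A_N,\mathbf Y_N,\mathbf u)\|\to\|P(\mathbf a,\mathbf y,\mathbf u)\|$. Writing $u_i=f(s_i)$, we may replace $\mathbf u$ by $\mathbf s$. By Lemma \ref{lem:Fock}, every limit point of $\|P(\mathbf A_N,\mathbf Y_N,\mathbf s)\|$ equals $\|P\|_{\mathcal M}$. By the second assumption, $\mathcal M$ is here the Fock module associated with $\mathcal B=\mathcal C^*(\mathbf a\otimes1,1\otimes\mathbf y)$ and $\eta=\id\otimes\tau$. The proof of the equality $\|P\|_\fr=\|P\|_{\mathcal M}$ does not use that the variables are matrices. Applied to the constant sequence $(\mathbf a,\mathbf y)$, it gives $\|P\|_{\mathcal M}=\|P(\mathbf a,\mathbf y,\mathbf s)\|$. \qed

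\section{Appendix: An estimate for polynomial representations}

\noindent We use the Pieri rule and the Weyl dimension formula, for which we refer to \cite{FH}. The irreducible representation of $\mathrm U(n)$ with highest weight $\lambda$ is denoted by $V_\lambda$. It is polynomial of degree at most $\nu$ if $\lambda_1\geq\dots\geq\lambda_n\geq0$ and $\sum\lambda_j\leq\nu$. We write $d\rho$ for the complexified differential of a representation $\rho$, and $e_{ij}$ for the matrix units.

\begin{Prop}[Long rows are detected by projections of small rank]\label{prop:rep}
Let $\rho$ be a unitary representation of $\mathrm U(n)$ on a space $V$, which is a direct sum of irreducible polynomial representations of degree at most $\nu$. Let $\kappa>0$, and let $E$ be the spectral projection for $[\kappa,\infty)$ of the operator
$$J=\sum_{i,j=1}^ne_{ij}\otimes d\rho(e_{ji})\quad\text{on }\C^n\otimes V.$$
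Then for every operator $R:\mathcal K'\to\mathcal K\otimes\C^n$,
$$\|(1_{\mathcal K}\otimes E)(R\otimes1_V)\|\leq\Big(1+\frac{2n}\kappa\Big)^{1/2}\fl_{2\nu/\kappa}(R).$$
\end{Prop}

\begin{proof}
We may assume that $V=V_\lambda$. Let $m=\lfloor2\nu/\kappa\rfloor$. If $m\geq n$, then $\fl_m(R)=\|R\|$ and there is nothing to prove, so we assume that $m<n$.

The space $\C^n\otimes V_\lambda$ is the direct sum, without multiplicity, of the $V_{\lambda+e_j}$ for which $\lambda+e_j$ is a highest weight. Let $P_j$ be the corresponding projections. The operator $2J$ is the Casimir operator of the tensor product minus those of the two factors. The Casimir operator acts on $V_\lambda$ as $\sum_j\lambda_j(\lambda_j+n+1-2j)$. Hence
$$J=\sum_j(\lambda_j-j+1)P_j ,$$
and these eigenvalues are distinct. Call $j$ long if $\lambda_j-j+1\geq\kappa$, so that $E$ is the sum of the $P_j$ with $j$ long. Since $j\lambda_j\leq\nu$, a long index satisfies $j\leq m$, and $\lambda_k\leq\kappa/2$ for $k>m$. We may assume that some index is long.

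Let $\Pi$ be the projection onto $\C^m\subset\C^n$, and let $v\in V_\lambda$ be a unit highest weight vector. Consider the positive operator
$$\Theta=\dim V_\lambda\int_{\mathrm U(n)}g\Pi g^*\otimes\rho(g)vv^*\rho(g)^*\,dg .$$
By Schur's lemma $\dim V_\lambda\int\rho(g)vv^*\rho(g)^*dg=1$, so
\begin{equation}\label{eq:Theta}
(R\otimes1)^*(1\otimes\Theta)(R\otimes1)\leq\fl_m(R)^2 .
\end{equation}
By Schur's lemma again, $\Theta=\sum_j\mu_jP_j$ with
$$\mu_j=\frac{\dim V_\lambda}{\dim V_{\lambda+e_j}}\,\Tr\big(P_j(\Pi\otimes vv^*)\big)\geq0 .$$

We compute $\mu_j$ for $j$ long. The vector $v$ generates an irreducible representation $V'_{\lambda'}$ of $\mathrm U(m)$, with highest weight $\lambda'=(\lambda_1\etc\lambda_m)$. The span of the $e_{ik}$ with $i\leq m<k$ annihilates $v$ and is normalized by $\mathrm U(m)$, so it annihilates $V'_{\lambda'}$. Therefore $J$ preserves $\C^m\otimes V'_{\lambda'}$, and acts there as the analogous operator for $\mathrm U(m)$. Comparing eigenvalues, we see that $P_j$ restricts to the projection onto $V'_{\lambda'+e_j}$. The partial trace of this projection over $\C^m$ is a scalar. Thus $\Tr(P_j(\Pi\otimes vv^*))=\dim V'_{\lambda'+e_j}/\dim V'_{\lambda'}$.

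Put $l_k=\lambda_k-k$. The Weyl dimension formula, for $\mathrm U(n)$ and for $\mathrm U(m)$, gives
$$\mu_j=\prod_{k=m+1}^n\frac{l_j-l_k}{l_j-l_k+1}.$$
For $k>m$ we have $l_j-l_k\geq\kappa/2+k-1$. Hence
$$\mu_j\geq\prod_{k=m+1}^n\frac{\kappa/2+k-1}{\kappa/2+k}=\frac{\kappa/2+m}{\kappa/2+n}\geq\Big(1+\frac{2n}\kappa\Big)^{-1}.$$
So $E\leq(1+2n/\kappa)\Theta$, and the result follows from \eqref{eq:Theta}.
\end{proof}

\end{document}
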